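\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=0.9in]{geometry}

\title{Basins of attraction without resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Diag}{Diag}

\begin{document}

\begin{abstract}
We show that Fatou's snail lemma fails in every dimension $d\ge3$. There is an automorphism of $\C^d$ with an invariant Fatou component on which the iterates converge to a fixed point whose eigenvalues have modulus one and satisfy no multiplicative relation.
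\end{abstract}

\maketitle

\section{introduction}

Let $F$ be a germ of biholomorphism of $\C^d$ fixing the origin $O$, and let $\lambda_1,\dots,\lambda_d$ be the eigenvalues of $dF_O$. By a {\it basin of attraction} we mean a non-empty connected open set, mapped into itself by $F$, on which the iterates $F^t$ converge to $O$ locally uniformly. When $F$ is an automorphism of $\C^d$, such a set lies in an invariant Fatou component all of whose orbits tend to $O$. Deciding which eigenvalues allow a basin is therefore a basic step in the classification of invariant Fatou components.

In one variable the answer is Fatou's {\it snail lemma}: a basin exists only if $|\lambda_1|<1$ or $\lambda_1=1$ (see \cite[\S16]{Mi}). P\'erez-Marco \cite{PM} later proved that an irrationally indifferent fixed point attracts no other orbit. For fixed points of $\C^2$ with one contracting eigenvalue, these results were extended by Lyubich and Peters \cite{LP} and by Lyubich, Radu and Tanase \cite{LRT}.

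When all the eigenvalues have modulus one, basins have been obtained from {\it resonances} $\lambda^P=1$. The tangent to the identity case goes back to \'Ecalle and Hakim (see the survey \cite{Re}). Bracci and Zaitsev \cite{BZ}, Bracci, Raissy and Zaitsev \cite{BRZ}, and Raissy and Vivas \cite{RV} treated more general resonant germs. They project the dynamics through the resonant monomials to a tangent to the identity germ, the {\it parabolic shadow}, and lift a basin of the shadow by controlling the motion in the fibers. With this method Bracci, Raissy and Stens\o nes \cite{BRS} found invariant Fatou components attracted by a fixed point with eigenvalues $\lambda,\bar\lambda$, where $|\lambda|=1$ and $\lambda$ is not a root of unity.

So no single eigenvalue has to be a root of unity, and the question raised by the snail lemma becomes: {\it if all the eigenvalues have modulus one, does a basin of attraction force a multiplicative relation among them?}

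We call the fixed point {\it totally irrational} if $|\lambda_j|=1$ for all $j$ and $\lambda^P\ne1$ for all $P\in\Z^d\setminus\{0\}$. The germ is then formally conjugate to its linear part. Under Brjuno's arithmetic condition the conjugacy converges and there is no basin. Without such a condition, the following elementary fact still rules out the polynomial rates of convergence found in \cite{BZ,BRZ,BRS,RV}.

\begin{proposition}\label{slow}
If $O$ is totally irrational for the germ $F$, and $F^t(x)\to O$ with $x\ne O$, then $\sum_t\|F^t(x)\|^k=\infty$ for every $k\ge1$.
\end{proposition}

Our main result answers the question in the negative. As far as we know, it gives the first invariant basin at a totally irrational fixed point in any dimension, even for germs.

\begin{theorem}\label{main}
For every $d\ge3$ there is a holomorphic automorphism $F$ of $\C^d$ with a totally irrational fixed point at $O$ and a Fatou component $\Omega$ such that
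$$
F(\Omega)=\Omega,\qquad O\in\partial\Omega,\qquad F^t\to O\ \text{ locally uniformly on }\Omega .
$$
Every neighborhood of $O$ contains a basin of attraction of $F$. The eigenvalues can be taken arbitrarily close to any prescribed $d$-tuple of numbers of modulus one.
\end{theorem}

We do not settle the case $d=2$; see Remark \ref{two}.

\smallskip
The strategy is to use the two-dimensional shadows of \cite{RV} infinitely many times, each time to exchange one resonance for another. Write $(s,z,w)$ for the coordinates of $\C^3$. Suppose that a compact set is driven towards the plane $\{w=0\}$ by a resonant monomial $v$, whose shadow is $1/v\mapsto1/v+1$. We perturb the map using two monomials $U,Z$ that generate all the relations among the eigenvalues. The main part of the perturbation has a shadow in the $(U,Z)$-plane that can be integrated explicitly. It first contracts the set onto the line $\{Z=1\}$, and then releases it towards the other plane $\{z=0\}$, much closer to $O$. From then on $U$ drives the motion, and the resonance $v$ has been destroyed. The contraction is strong enough for the process to be repeated with $z$ and $w$ interchanged. In the limit no resonance is left.

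The passage to the limit through resonant rotations follows Anosov and Katok \cite{AK}. The idea of letting the coordinates decrease one another in turn, through successive resonances, is due to Fayad, Marco and Sauzin \cite{FMS}. They obtained a Gevrey symplectomorphism of $\R^6$ with one orbit converging to a non-resonant elliptic point. Their perturbations are built from cut-off functions, which have no holomorphic counterpart. We must also control an open set, and this open set has to meet its own image.

\medskip
Section 2 contains the proof of Proposition \ref{slow}, two interpolation lemmas, and the induction hypothesis. In section 3 we carry out the exchange of resonances and construct the example in $\C^3$. In section 4 we complete the proof of Theorem \ref{main} and comment on dimension two.

\section{preliminaries}

We use the maximum norm on $\C^d$.

\begin{proof}[Proof of Proposition \ref{slow}]
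After a polynomial change of coordinates, $F(x)=\Diag(\lambda_j)x+O(\|x\|^{k+1})$. Hence $\|F(x)\|\ge\|x\|(1-C\|x\|^k)$ near $O$. If the series converged, the orbit would stay away from $O$.
\end{proof}

We now describe the maps of $\C^3$ that we work with. A power series in $(s,z,w)$ is {\it conic of aperture $C$} if each of its monomials $s^lz^jw^k$ satisfies $j,k\ge1$ and $l+j+k\le C\min(j,k)$. In particular, the coefficient of any given power of $w$, or of $z$, is a polynomial of bounded degree. A map is {\it conic} if it has the form
$$
G(s,z,w)=\big(\mu_1(s+g_1),\ \mu_2z(1+g_2),\ \mu_3w(1+g_3)\big)
$$
with $\mu_1,\mu_2,\mu_3\in\C^*$ and $g_1,g_2,g_3$ conic. Such a map is linear on $\{zw=0\}$. We call $g=(g_1,g_2,g_3)$ its {\it nonlinear part}, and identify it with the {\it conic vector field} $g_1\partial_s+g_2z\partial_z+g_3w\partial_w$. Compositions and inverses of conic maps of aperture $C$ are conic of aperture $C$. We write $G\equiv G'$ mod $w^L$ if the linear parts agree and $w^L$ divides the difference of the nonlinear parts. This relation is compatible with composition.

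Let $\Lambda$ be the linear part of $G$. Let $\Phi$ be conic and tangent to the identity, with nonlinear part $\varphi$ divisible by $w^k$, and let $\Lambda^*\varphi$ be the nonlinear part of $\Lambda^{-1}\Phi\Lambda$. Substitution shows that, modulo $w^{k+1}$,
\begin{equation}\label{rule}
G\circ\Phi^{\pm1}\ \text{ has nonlinear part }\ g\pm\varphi,\qquad
\Phi\circ G\ \text{ has nonlinear part }\ g+\Lambda^*\varphi .
\end{equation}
All of this holds equally with $z$ in place of $w$.

The next two lemmas are variants of the Anders\'en--Lempert decomposition \cite{AL,Va} and of jet interpolation by automorphisms \cite{Fo,We}. A {\it monomial field} is a field $V=s^lz^jw^k\partial$ with $l\ge0$, $j,k\ge1$ and $\partial\in\{\partial_s,z\partial_z,w\partial_w\}$. In a holomorphic family of automorphisms, the inverses are also required to depend holomorphically on the parameter.

\begin{lemma}\label{mono}
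For each monomial field $V=s^lz^jw^k\partial$ there is a holomorphic family $(\Phi^V_a)_{a\in\C}$ of conic automorphisms of $\C^3$, tangent to the identity and of fixed aperture, whose nonlinear part is an entire function of $(s,az^jw^k)$ of the form $aV+O\big((az^jw^k)^2\big)$.
\end{lemma}

\begin{proof}
Put $\mu=z^jw^k$. For $l\ge0$ and $c\in\C$, consider
$$
W_{l,c}=(s-c)^l\mu\,\big(j(s-c)\partial_s-lz\partial_z\big),\qquad W'_l=s^l\mu\,(kz\partial_z-jw\partial_w).
$$
Each is an affine field multiplied by one of its first integrals. So it is complete, and its time-$a$ map is conic of fixed aperture, with nonlinear part an entire function of $(s,a\mu)$. These properties survive composition. It therefore suffices to write $V$ as a linear combination of such fields and to compose the corresponding flows.

The span of the $W_{l,c}$ contains their derivatives in $c$. Thus it contains $\mu\partial_s$ and the two fields
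$$
s^l\mu\,(js\partial_s-lz\partial_z),\qquad s^l\mu\,\big(j(l+2)s\partial_s-(l+1)^2z\partial_z\big).
$$
Since $(l+1)^2\ne l(l+2)$, it contains $s^{l+1}\mu\partial_s$ and $s^l\mu z\partial_z$. Using $W_l'$ we also get $s^l\mu w\partial_w$.
\end{proof}

\begin{lemma}\label{jets}
Let $X_e$ be the sum of a diagonal linear field and a polynomial conic field, depending linearly on a parameter $e\in\C^q$, and let $M_e$ be its time-one map. For every $L$ there is a holomorphic family of conic automorphisms $\Phi_e$ of $\C^3$, of fixed aperture, with $\Phi_0=\id$ and $\Phi_e\equiv M_e$ mod $w^L$.
\end{lemma}

\begin{proof}
The Lie series shows that $M_e$ is conic of fixed aperture, with Taylor coefficients entire in $e$. Its linear part solves the problem modulo $w$. Suppose that $\Phi_e\equiv M_e$ mod $w^k$. The terms of degree $k$ in $w$ in the difference of the nonlinear parts of $M_e$ and $\Phi_e$ form a finite sum $\sum a_V(e)V$ of monomial fields, with $a_V$ entire and $a_V(0)=0$. By \eqref{rule}, composing $\Phi_e$ on the right with the maps $\Phi^V_{a_V(e)}$ gives a congruence modulo $w^{k+1}$.
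\end{proof}

On any fixed polydisc $M_e$ is defined for small $e$. There, by the Schwarz lemma, the nonlinear parts of $\Phi_e$ and $M_e$ differ by $O(|w|^L)$, uniformly in $e$.

\smallskip
Fix an irrational number $\tau>0$ and set
$$
\Lambda_{\alpha,\beta}=\Diag\big(e^{2\pi i\tau},e^{-2\pi i\tau\alpha},e^{-2\pi i\tau\beta}\big).
$$
Given integers $m\ge n\ge2000$, put $N=mn-1$. We say that $(\alpha,\beta)\in(0,1)^2$ has {\it type $(n,m)$} if
$$
\alpha=A/N,\qquad\beta=B/N,\qquad A,B\in\Z,\qquad\gcd(A,N)=1,\qquad m\alpha+\beta\in\Z .
$$
Then $\alpha+n\beta=n(m\alpha+\beta)-A$ is an integer too. The eigenvalues of $\Lambda_{\alpha,\beta}$ satisfy $\lambda_1^l\lambda_2^j\lambda_3^k=1$ exactly when $l=j\alpha+k\beta$, and this forces $j\equiv km$ mod $N$. As $(n-2)(m+1)<N$, we get, for integers $l,j,k$,
\begin{equation}\label{short}
l=j\alpha+k\beta\quad\text{and}\quad|j|,|k|\le n-2\qquad\Longrightarrow\qquad l=j=k=0 .
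\end{equation}

The points whose orbits we follow are parametrized by the convex compact set
$$
K=\{(\sigma,x,q)\in\C^3:\ |\sigma-2\pi i\tau q|\le1/3,\ |x|\le1/30,\ |q|\le2\}.
$$
For a function $\varphi$ on $K$, let $\osc\varphi$ be the diameter of $\varphi(K)$. Logarithms of zero-free continuous functions on $K$ are taken to be continuous, so their oscillation does not depend on the branch.

\begin{defin}\label{adm}
Let $F$ be a conic automorphism with linear part $\Lambda_{\alpha,\beta}$, where $(\alpha,\beta)$ has type $(n,m)$, and with nonlinear part $g$. Let $\iota\colon K\to\C^3$ be continuous. For a function $\varphi$ on $\C^3$ write $\varphi_t=\varphi\circ F^t\circ\iota$. The pair $(F,\iota)$ is {\it admissible of type $(n,m)$} if, for some non-zero constant multiple $v$ of $s^{\alpha+n\beta}zw^n$, the following hold.
\begin{itemize}
\item[(a)] $w^{2n}$ divides $g_1$ and $g_2$, $w^n$ divides $g_3$, and near each compact subset of $\{w=0,\ sz\ne0\}$
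$$v\circ F=\frac{v}{1+v}\,\big(1+O(w^{3n})\big).$$
\item[(b)] The limits
$$s_\infty=\lim e^{-2\pi i\tau t}s_t,\qquad z_\infty=\lim e^{2\pi i\tau\alpha t}z_t,\qquad\psi=\lim\,(1/v_t-t)$$
exist uniformly on $K$, and $s_\infty z_\infty$ has no zeros.
\item[(c)] $\osc\log(s_\infty^Az_\infty^N)<1/10$ and $\osc(\log s_\infty-2\pi i\tau\psi)<1$.
\end{itemize}
The {\it size} of the pair is $\max_K\max(|s_\infty|,|z_\infty|)$.
\end{defin}

Condition (b) implies $w_t\to0$, so the orbits approach a plane on which $F$ is a rotation. The last inequality in (c) says that the Fatou coordinate $\psi$ of the shadow is synchronized with this rotation.

\begin{lemma}\label{start}
For every $(\alpha,\beta)$ of type $(n,m)$ there is an admissible pair $(F_0,\iota)$ with linear part $\Lambda_{\alpha,\beta}$ such that $\iota(K)\subset(\C^*)^3$, the set $\mathcal V=\iota(\operatorname{int}K)$ is open, and $F_0(\mathcal V)\cap\mathcal V\ne\emptyset$.
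\end{lemma}

\begin{proof}
Let $v=s^{\alpha+n\beta}zw^n$. The time-one map $M$ of $-\frac vn\,w\partial_w$ fixes $s$ and $z$, and adds $1$ to $1/v$. By Lemma \ref{jets} there is a conic automorphism $F_0\equiv\Lambda_{\alpha,\beta}\circ M$ mod $w^{3n}$, and it satisfies (a). For large $R>0$ put
$$
\iota(\sigma,x,q)=\big(e^\sigma,\ e^{x/N-\alpha\sigma},\ (R+q)^{-1/n}e^{-x/(nN)-\beta\sigma}\big).
$$
This is a local biholomorphism, along which $s^Az^N=e^x$ and $1/v=R+q$. While $s$ and $z$ stay in a compact subset of $\C^*$, the map $F_0$ reads
$$(\sigma,x,q)\mapsto(\sigma+2\pi i\tau,\,x,\,q+1)+O(|R+q|^{-2}).$$
By induction, the errors along an orbit starting in $K$ add up to $O(1/R)$. This gives (b) and (c) for large $R$. Finally, $(0,0,0)$ and $(2\pi i\tau,0,1)$ are interior points of $K$, so $\iota(0)$ and $F_0(\iota(0))$ both lie in $\mathcal V$.
\end{proof}

\section{totally irrational fixed points in dimension three}

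The inductive step is the following statement. Automorphisms are said to converge when they and their inverses converge locally uniformly.

\begin{proposition}\label{step}
Let $(F,\iota)$ be admissible of type $(n,m)$ and size $r$, and let $\eta>0$. There are an integer $t_*$ and a sequence of conic automorphisms $\widetilde F$ converging to $F$, each having the following properties.
\begin{itemize}
\item[(i)] For all $t\ge t_*$, the set $\widetilde F^t(\iota(K))$ lies in $\{|s|\le2r,\ |z|\le4r,\ |w|\le\eta\}$.
\item[(ii)] There is a conic automorphism $H$, tangent to the identity, such that $(H\widetilde FH^{-1},H\circ\iota)$ is admissible once $z$ and $w$ are interchanged. Its size is at most $r/2$, and its type is $(m,m')$ with $m'>m$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose $t_*$ so that $|s_t|,|z_t|<3r/2$ and $|w_t|<\eta/2$ along the $F$-orbits for $t\ge t_*$.

\smallskip\noindent{\bf Step 1: the perturbation.}
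Let $Z$ be the constant multiple of $s^Az^N$ for which $Z_\infty=\lim Z_t$ equals $1$ at the center of $K$. By (c), $|\log Z_\infty|<1/10$. Let $U$ be a constant multiple of $s^{m\alpha+\beta}z^mw$ with
$$U^n=vZ.$$
For large $t$, the quotient $U_t/(v_t^{1/n}Z_t^{1/n})$, formed with principal roots, is an $n$-th root of unity. It is constant on $K$ by connectedness, and independent of $t$ because $U_{t+1}/U_t\to1$. We choose $U$ so that it equals $1$. Set
$$Y=1/Z,\qquad\kappa=N/m\ge n-1 .$$
Both $U$ and $Z$ are invariant under $\Lambda_{\alpha,\beta}$. The fields dual to $(\log s,\log U,\log Z)$ are
$$
E_s=s\partial_s-\alpha z\partial_z-\beta w\partial_w,\qquad E_U=w\partial_w,\qquad E_Z=\tfrac1N(z\partial_z-mw\partial_w).
$$

Since $\gcd(m,N)=1$, there are arbitrarily large $N'$ with $N'\equiv-1$ mod $m$ and $AN'\equiv-1$ mod $N$. Write $N'=mm'-1$ and $AN'+1=A'N$, and put
\begin{equation}\label{newfreq}
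\alpha'=\frac{A'}{N'}=\alpha+\frac1{NN'},\qquad\beta'=\beta-\frac m{NN'} .
\end{equation}
As $m\alpha'+\beta'=m\alpha+\beta\in\Z$, we have $\beta'=B'/N'$ with $B'\equiv-mA'$ mod $N'$. Hence $\gcd(B',N')=1$ and $m'\beta'+\alpha'\in\Z$. So $(\beta',\alpha')$ has type $(m,m')$ when $N'$ is large. Define $\rho>0$ and the other parameters by
$$
\eps=\frac{2\pi\tau}{N'}=\rho^{20},\qquad\delta=\rho^6,\qquad t_1=\lfloor\rho^{-7}\rfloor,\qquad T=\rho^{-8}.
$$
From now on $N'\to\infty$, that is, $\rho\to0$. The symbols $O$, $\lesssim$, $\asymp$ involve constants that may depend on $(F,\iota)$, but not on $\rho$, on the time $t$, or on the point of $K$. The symbol $o(1)$ refers to $\rho\to0$ and is uniform in the same sense.

We shall compare orbits with the real sequence $P_0=0$, $P_{t+1}=(P_t^n+1)^{1/n}+\delta$. Put $\Delta_t=P_{t+1}-P_t$. By induction $\max(t^{1/n},\delta t)\le P_t\le t^{1/n}+\delta t$. Hence, for $t\ge1$,
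\begin{equation}\label{ref}
P_t\asymp t^{1/n}+\delta t,\qquad\Delta_t\asymp P_t^{1-n}+\delta\asymp P_t/t .
\end{equation}
Let $b=\big(\sum_{1\le t<t_1}P_t^{-2}\big)^{-1}$. The terms with $t\le\rho^{-6}$ show that $b\lesssim\rho^{6-12/n}=o(\rho^5)$.

Consider the polynomial vector fields
\begin{align*}
X_1&=\rho\,U^{150}(1-Z)\,\big(E_Z+\tfrac1nE_U\big),\\
X_2&=-\delta UE_U+\big[(\rho^4U^2-\kappa\delta U)(1-Z)-i\eps\big]E_Z-bU^2E_s ,
\end{align*}
with time-one maps $M_1$ and $M_2$. The flow of $X_1$ preserves $s$ and $v$, and satisfies $\dot Y=-\rho U^{150}(Y-1)$. The flow of $X_2$ satisfies
\begin{equation}\label{shadow}
\dot U=-\delta U^2,\qquad\dot Y=(\kappa\delta U-\rho^4U^2)(Y-1)+i\eps Y,\qquad\dot s=-bU^2s .
\end{equation}
The first two equations are the shadow mentioned in the introduction. Apply Lemma \ref{jets} with $L=3n$, using the parameter $\rho$ for $X_1$ and $(\delta,\rho^4,\eps,b)$ for $X_2$. We get automorphisms $\Phi_1\equiv M_1$ and $\Phi_2\equiv M_2$ mod $w^{3n}$. Define
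$$\widetilde F=\Phi_2\circ\Phi_1\circ F .$$
Then $\widetilde F\to F$, the aperture of $\widetilde F$ does not depend on $\rho$, and its linear part is $\Lambda'=\Lambda_{\alpha',\beta'}$.

\smallskip\noindent{\bf Step 2: the orbits up to time $t_1$.}
The subscript $t$ now refers to the orbits of $\widetilde F$, while $s_\infty,z_\infty,Z_\infty,\psi$ still denote the limits for $F$. Put $p=Z^{1/n}/U$, so that $p^n=1/v$, and define $\xi_t$ by
$$p_t=P_t+\xi_t\Delta_t .$$
Since $\widetilde F\to F$, we can let an integer $t_0=t_0(\rho)\le\rho^{-1}$ tend to infinity so slowly that the orbits of $\widetilde F$ and $F$ differ by $o(1)$ up to time $t_0$, and
$$
p_{t_0}=(t_0+\psi+o(1))^{1/n},\qquad Z_{t_0}=Z_\infty+o(1),\qquad e^{-2\pi i\tau t_0}s_{t_0}=s_\infty+o(1).
$$
We have $P_{t_0}^n=t_0+o(1)$ and $\Delta_{t_0}=(1+o(1))\,t_0^{1/n-1}/n$, so $\xi_{t_0}=\psi+o(1)$.

We prove by induction that, for $t_0\le t\le t_1$,
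\begin{equation}\label{boot1}
|\xi_t-\psi|\le1,\qquad|Y_t-1|\le1/4,\qquad1/3\le|s_t/s_\infty|\le3/2 .
\end{equation}
Assuming \eqref{boot1} up to some time, we derive sharper bounds up to the next one.

Under \eqref{boot1}, $s_t$ and $z_t$ lie in a fixed compact subset of $\C^*$. Also $p_t=P_t(1+O(1/t))$, and $|w_t|\asymp|U_t|\asymp1/P_t$ is $o(1)$ and $\gtrsim\rho$. In particular $\delta U_t=o(\rho^4U_t^2)$. Moreover $|\arg U_t|\le1/n$, so $U_t^2$ and $U_t^{150}$ lie in a narrow sector around the positive axis.

By (a), $F$ replaces $p$ by $p(1+p^{-n})^{1/n}(1+O(U^{3n}))$. It also changes $Y$, and the rotated value of $s$, by $O(U^{2n})$. The map $M_1$ preserves $p$. The map $M_2$ replaces $p=Y^{-1/n}/U$ by $(p+\delta Y^{-1/n})(Y/\widehat Y)^{1/n}$, where $\widehat Y=Y+O(\rho^4|Y-1|+\eps)$ is the new value of $Y$. Passing from $M_1,M_2$ to $\Phi_1,\Phi_2$ costs relative errors $O(U^{3n})=O(t^{-3})$. With $f(p)=p(1+p^{-n})^{1/n}+\delta$, we obtain
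\begin{align}
p_{t+1}&=f(p_t)\,\big(1+O(t^{-3}+\eps+\rho^4t^{-2}+\rho^4|Y_t-1|)\big),\label{ep}\\
Y_{t+1}-1&=(Y_t-1)\exp\big(-(1+o(1))(\rho U_t^{150}+\rho^4U_t^2)\big)+O(\eps+P_t^{-2n}),\label{eY}\\
s_{t+1}&=e^{2\pi i\tau}s_t\exp\big(-(1+o(1))\,bU_t^2+O(t^{-2})\big).\label{es}
\end{align}

We begin with $Y$. The exponential in \eqref{eY} has modulus at most $e^{-c\gamma_t}$, where $c>0$ is fixed and $\gamma_t=\rho P_t^{-150}+\rho^4P_t^{-2}$. Summing the errors gives $|Y_t-1|\le e^{1/10}-1+o(1)<1/8$.

For $t\ge\rho^{-7/4}$ we can do better, because $t\gamma_t\gtrsim\rho^{-1/4}$. Indeed, if $t\le\rho^{-6}$, then $\gamma_t\gtrsim\rho^{1+900/n}\ge\rho^{3/2}$. If $\rho^{-6}\le t\le t_1$, then $P_t\lesssim\rho^{-7/n}\delta t$, and so $t\gamma_t\gtrsim\rho^{-1+14/n}$. Iterate \eqref{eY} over the interval $[t/2,t]$, on which $P$ varies by a bounded factor, and sum a geometric series. This yields
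\begin{equation}\label{lock}
|Y_t-1|\lesssim e^{-ct\gamma_t/3}+\eps t+P_t^{-2n}/\gamma_t\lesssim\eps t+\rho^{-1}t^{-19/10}=o(1)\qquad(t\ge\rho^{-7/4}).
\end{equation}

Next we treat $\xi$. We have $f'(p)=1+O(p^{-n})$ and $f''(p)=O(p^{-n-1})$, while $\Delta_tP_t^{-n-1}\lesssim t^{-2}$ by \eqref{ref}. Therefore
$$
f(p_t)-f(P_t)=\xi_t\Delta_t\big(f'(P_t)+O(t^{-2})\big),\qquad
\Delta_{t+1}=f(P_{t+1})-f(P_t)=\Delta_t\big(f'(P_t)+O(t^{-2})\big).
$$
Together with \eqref{ep} and \eqref{ref}, this gives
$$
\xi_{t+1}-\xi_t=O\big(t^{-2}+\eps t+\rho^4/t+\rho^4t\,|Y_t-1|\big).
$$
The first three terms have sum $o(1)$ over $[t_0,t_1]$. By \eqref{lock}, the sum of the last one is
$$O\big(\rho^4\rho^{-7/2}+\rho^4\eps t_1^3+\rho^3t_1^{1/10}\big)=o(1).$$
Hence $\xi_t=\psi+o(1)$.

Finally, \eqref{lock} gives $U_t=(1+o(1))/P_t$ for $t\ge\rho^{-7/4}$, and earlier times contribute $o(1)$ to the sum of the exponents in \eqref{es}. Thus
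$$
s_t=e^{2\pi i\tau t}s_\infty\exp\Big(-b\sum_{1\le t'<t}P_{t'}^{-2}+o(1)\Big),
$$
and $b$ times the sum lies in $[0,1]$. This completes the proof of \eqref{boot1}.

Set $\zeta=1/(\delta U)=pY^{1/n}/\delta$. At time $t_1$ we have $P_{t_1}/\delta=(1+o(1))t_1$ and $\Delta_{t_1}=(1+o(1))\delta$. Our estimates then give
\begin{equation}\label{att1}
Y_{t_1}=1+O(\rho^{12}),\quad\zeta_{t_1}=P_{t_1}/\delta+\psi+o(1),\quad s_{t_1}=e^{2\pi i\tau t_1}s_\infty e^{-1+o(1)},\quad|w_{t_1}|\lesssim\rho .
\end{equation}

\smallskip\noindent{\bf Step 3: a normal form along $\{z=0\}$.}
Let $\M=M_2\circ\Lambda_{\alpha,\beta}$, and let $\Pi_R=\{|s|\le R,\ |z|\le R,\ |w|\le R\rho\}$. We claim that there is a conic automorphism $H$, tangent to the identity, such that $G=H\widetilde FH^{-1}$ satisfies $G\equiv\M$ mod $z^{3m}$, and such that on $\Pi_R$, for each fixed $R$,
\begin{equation}\label{nf}
\begin{aligned}
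&\text{the nonlinear parts of $H^{\pm1}$ are $O(\rho^{70})$,}\\
&\text{the nonlinear parts of $G$ and $\M$ differ by $O(\rho^{70}|z|^{3m})$.}
\end{aligned}
\end{equation}

To prove this, conjugate all maps by $S(s,z,w)=(s,\eps^{1/m}z,\rho w)$, which replaces each nonlinear part $g$ by $g\circ S$. In the rescaled coordinates, estimates are meant on every fixed polydisc. The nonlinear part of $\M$ is divisible by $z^m$, so it becomes $O(\eps)$. Since $\widetilde F\equiv\M$ mod $w^{150}$, the difference of the nonlinear parts of $\widetilde F$ and $\M$ is divisible by $zw^{150}$ and becomes $O(\rho^{150})$.

Suppose that, after some conjugations, this difference is $O(\rho^{150})$, has aperture independent of $\rho$, and is divisible by $z^jw^{150}$ with $1\le j<3m$. Its terms of degree $j$ in $z$ form a sum $\sum c_VV$ with $c_V=O(\rho^{150})$. Here $V=s^lz^jw^k\partial$ runs over a finite list independent of $\rho$, and $k\ge150$.

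Put $l'=l-1$ if $\partial=\partial_s$, and $l'=l$ otherwise. Then $\Lambda'^*V=e^{2\pi i\tau\theta}V$, where, by \eqref{newfreq},
$$
\theta=l'-j\alpha'-k\beta'=(l'-j\alpha-k\beta)+\frac{km-j}{NN'} .
$$
The first summand is a fixed rational number, $\tau$ is irrational, and $km-j>0$. Hence $|e^{2\pi i\tau\theta}-1|\gtrsim\eps$. By \eqref{rule}, conjugation by $\Phi^V_a$ with
$$a=-c_V/(e^{2\pi i\tau\theta}-1)=O(\rho^{130})$$
removes the term $c_VV$, and changes no other term of degree at most $j$ in $z$. The map being conjugated has nonlinear part $O(\eps)$. By the Cauchy estimates, this nonlinear part changes by
$$-c_VV+O(|a|\eps+|a|^2)=O(\rho^{150}).$$
Divisibility of the difference by $w^{150}$ is preserved. Treating each $V$ in turn, we pass from $j$ to $j+1$.

Let $H$ be the composition of these finitely many conjugacies, written in the original coordinates. Its factors are the maps $S\Phi^V_aS^{-1}=\Phi^V_{a'}$ with $a'=a\eps^{-j/m}\rho^{-k}$. On $\Pi_R$ we have $|a'z^jw^k|\lesssim\rho^{130}\eps^{-3}=\rho^{70}$. This proves the first line of \eqref{nf}. It also shows that the nonlinear parts of $G$ and $\M$ differ by $O(\rho^{70})$ on $\Pi_R$. The second line follows from the Schwarz lemma.

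\smallskip\noindent{\bf Step 4: integration of the shadow.}
Put
$$h(\zeta)=(\zeta/T)^\kappa\exp(T/\zeta+i\eps\zeta).$$
In the variables $(\zeta,Y)$, the first two equations of \eqref{shadow} become
$$\dot\zeta=1,\qquad\dot Y=(h'/h)(Y-1)+i\eps.$$
A particular solution and a first integral are
$$
Y^*(\zeta)=1+i\eps\,h(\zeta)\int_0^\zeta\frac{du}{h(u)},\qquad I(\zeta,Y)=\frac{Y-Y^*(\zeta)}{h(\zeta)},
$$
where we integrate first along the positive axis and then vertically. So $\M$ adds $1$ to $\zeta$ and preserves $I$.

Write $x=\operatorname{Re}\zeta$. We work on the half-strip $x\ge t_1/2$, $|\operatorname{Im}\zeta|\le\max_K|\psi|+3$. There $h'/h=O(\rho^6)$, so $h(\zeta)=(1+o(1))h(x)$. On the positive axis, $|h|$ decreases on $(0,T/\kappa]$, is $\asymp1$ on $[T/\kappa,T]$, and is $\asymp(x/T)^\kappa$ on $[T,\infty)$. In particular
\begin{equation}\label{hdec}
|h(x)|\lesssim|h(u)|\qquad\text{for }0<u\le x\le T .
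\end{equation}
We claim that
\begin{equation}\label{Ystar}
|Y^*(\zeta)|\ge3/4,\qquad|Y^*(\zeta)|\asymp1+\eps T(x/T)^\kappa\lesssim|h(\zeta)| .
\end{equation}
For $x\le T$, \eqref{hdec} gives $Y^*=1+O(\eps T)$, and $\eps T=\rho^{12}$. For $x\ge T$, dominated convergence gives
\begin{equation}\label{gamma}
\int_0^\zeta\frac{du}{h(u)}=T\Big(\int_0^{x/T}u^{-\kappa}e^{-1/u}\,du+o(1)\Big),
\end{equation}
and the last integral lies between two positive constants. So $Y^*-1$ has modulus $\asymp\eps T(x/T)^\kappa$ and argument $\pi/2+\eps x+o(1)$. If $\eps x\le1/2$, this value of the argument forces $|Y^*|\ge\frac34\max(1,|Y^*-1|)$. If $\eps x\ge1/2$, then $|Y^*-1|\gtrsim(\eps T)^{1-\kappa}\to\infty$. This proves \eqref{Ystar}.

\smallskip\noindent{\bf Step 5: the orbits after time $t_1$.}
The subscript $t$ now refers to the points $G^t\circ H\circ\iota=H\circ\widetilde F^t\circ\iota$. By \eqref{nf}, the estimates \eqref{att1} remain true. We prove by induction that, for all $t\ge t_1$,
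\begin{equation}\label{boot2}
|\zeta_t-\zeta_{t_1}-(t-t_1)|\le1,\qquad|Y_t/Y^*(\zeta_t)-1|\le1/4,\qquad1/3\le|s_t/s_\infty|\le1/2 .
\end{equation}
Under \eqref{boot2}, $\zeta_t$ lies in the half-strip, $x_t=\operatorname{Re}\zeta_t\asymp t$, and $|Y_t|\ge1/2$. By \eqref{Ystar},
\begin{equation}\label{zw}
|z_t|^m\asymp|Y_t|^{-1/\kappa}\lesssim\min(1,\rho^{-9}/t),\qquad
|w_t|\asymp|U_t||Y_t|^{1/\kappa}\lesssim\frac1{\delta t}+\frac1{\delta T}\lesssim\rho .
\end{equation}
So the point lies in $\Pi_R$ for a fixed $R$. By \eqref{nf}, the values of $s$, $U$, $Y$ at its images under $G$ and under $\M$ differ by relative errors $O(\rho^{70}|z_t|^{3m})=O(\rho^{43}t^{-3})$. Thus
\begin{equation}\label{tail}
\zeta_{t+1}=\zeta_t+1+O(\rho^{43}t^{-2}),\qquad
s_{t+1}=e^{2\pi i\tau}s_t\big(1+O(b\delta^{-2}t^{-2}+\rho^{43}t^{-3})\big).
\end{equation}
Over $t\ge t_1$ these errors add up to $O(\rho^{50})$ and $o(1)$ respectively, because $b=o(\rho^5)$. This improves the first and third bounds in \eqref{boot2}.

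For the second bound, note that $\partial_YI=1/h$ and $\partial_\zeta I=-\big((h'/h)(Y-1)+i\eps\big)/h$. Since $\M$ preserves $I$, we get
\begin{equation}\label{dI}
|I_{t+1}-I_t|\lesssim\rho^{43}t^{-2}\,|Y_t|/|h(\zeta_t)|\lesssim\rho^{43}t^{-2}.
\end{equation}
Moreover $Y_{t_1}-Y^*(\zeta_{t_1})=o(1)$ and $|h(\zeta_{t_1})|\gtrsim\rho^\kappa e^{1/(2\rho)}$. Hence $I_t=O(\rho^{50})$.

If $x_t\ge T$, then \eqref{Ystar} gives
$$|Y_t/Y^*(\zeta_t)-1|=|I_t\,h(\zeta_t)/Y^*(\zeta_t)|\lesssim\rho^{50}/(\eps T)=\rho^{38}.$$
If $x_t\le T$, we sum the first inequality of \eqref{dI} and use \eqref{hdec} to get
$$
|Y_t-Y^*(\zeta_t)|=|I_t\,h(\zeta_t)|\lesssim|Y_{t_1}-Y^*(\zeta_{t_1})|+\rho^{50}=o(1).
$$
This completes the proof of \eqref{boot2}.

We can now prove (i). For $t_*\le t\le t_0$ it follows from the choice of $t_*$ and $t_0$. For $t\ge t_0$, the bounds \eqref{boot1}, \eqref{boot2} and \eqref{zw} give $|s_t|\le3r/2$, $w_t=o(1)$, and
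$$
|z_t/z_\infty|^N=|Z_t/Z_\infty|\,|s_\infty/s_t|^A\le2e^{1/10}\,3^A\le3^N .
$$
For $t\ge t_1$, undoing $H$ moves the points by $o(1)$. So (i) holds for small $\rho$.

\smallskip\noindent{\bf Step 6: the new pair is admissible.}
We check Definition \ref{adm} for $(G,H\circ\iota)$, with $z$ and $w$ interchanged. The new monomial is $v'=\delta U=1/\zeta$, a constant multiple of $s^{\beta'+m\alpha'}wz^m$. Since $E_U+\kappa E_Z=\frac1mz\partial_z$, we have
$$
X_2=-i\eps E_Z-\frac{v'}m\,z\partial_z+\big(\text{a conic field divisible by }z^{2m}\big).
$$
Also $v'\circ\M=v'/(1+v')$. So (a) holds for $\M$, and therefore for $G\equiv\M$ mod $z^{3m}$.

By \eqref{tail} and \eqref{att1}, the limits $s'_\infty=\lim e^{-2\pi i\tau t}s_t$ and $\psi'=\lim(\zeta_t-t)$ exist uniformly, and
\begin{equation}\label{newlim}
s'_\infty=s_\infty e^{-1+o(1)},\qquad\psi'=\psi+\mathrm{const}+o(1).
\end{equation}
Here and below, ``const'' may depend on $\rho$ but not on the point of $K$. Thus the second inequality of (c) persists for small $\rho$.

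By \eqref{dI}, $I_t$ converges uniformly to a function $I_\infty=O(\rho^{50})$. Using \eqref{gamma}, we find that
$$
\frac{Y_t}{h(\zeta_t)}\ \longrightarrow\ I_\infty+i\eps\int_0^\infty\frac{du}{h(u)}=\mathrm{const}\cdot\big(1+O(\rho^{38})\big)
$$
uniformly, with a non-zero constant. Now $s^Bw^N$ is a constant multiple of $U^NY^m$, and $\kappa m=N$. Hence
$$
s_t^Bw_t^N=\mathrm{const}\cdot\big(Y_t/h(\zeta_t)\big)^m\exp(mT/\zeta_t+im\eps\zeta_t).
$$
As $2\pi\tau N\beta'=2\pi\tau B-m\eps$, the $N$-th power of $e^{2\pi i\tau\beta't}w_t$ converges uniformly to a zero-free function. The quotient of two consecutive terms of the sequence $e^{2\pi i\tau\beta't}w_t$ tends to $1$, because $z_t\to0$. So the sequence itself converges uniformly to a zero-free function $w'_\infty$. This proves (b), and gives
$$
N\log w'_\infty=\mathrm{const}+im\eps\psi'-B\log s'_\infty+O(\rho^{38}).
$$
Multiply by $N'/N$, and use $N'\eps=2\pi\tau$ and $B'-N'\beta=-1/\kappa$. We obtain
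$$
\log\big((s'_\infty)^{B'}(w'_\infty)^{N'}\big)=\mathrm{const}-\frac1\kappa\big(\log s'_\infty-2\pi i\tau\psi'\big)+O(\rho^{18}).
$$
The right-hand side has oscillation at most $1/\kappa+o(1)<1/10$. This is the first inequality of (c). Finally, $|s'_\infty|\le r/2$ by \eqref{newlim}, and $|w'_\infty|\lesssim\rho$ by \eqref{zw}. This proves (ii).
\end{proof}

\begin{theorem}\label{three}
Let $(\alpha,\beta)$ have type $(n,m)$, and let $(F_0,\iota)$ and $\mathcal V$ be given by Lemma \ref{start}. Arbitrarily close to $F_0$ there is an automorphism $F$ of $\C^3$, with a totally irrational fixed point at $O$, such that $F(\mathcal V)\cap\mathcal V\ne\emptyset$ and $F^t\to O$ uniformly on $\iota(K)$. The second component of $F$ is $\lambda_2z\,\phi$, where $\phi$ is a zero-free entire function with $\phi(O)=1$.
\end{theorem}

\begin{proof}
The topology we use on the automorphisms of $\C^3$ comes from a complete metric. We construct conic automorphisms $F_k$, increasing times $T_k$, and nested closed balls $\mathcal B_k$ centered at $F_k$, with radii tending to zero. Each $F_k$ comes with an automorphism $H_k$ such that $(H_kF_kH_k^{-1},H_k\circ\iota)$ is admissible, of size $r_k\le2^{-k}r_0$ and of type $(n_k,m_k)$, with $n_k\ge k+2$ and $m_k\ge k+3$. The map $H_k$ is a conic automorphism tangent to the identity, possibly followed by the interchange of $z$ and $w$. We start with $H_0=\id$.

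Suppose that $F_k$ and $H_k$ are given. On $\{w=0\}$ the map $H_k^{-1}$ preserves the norm. So, for small $\eta$, it sends $\{|s|\le2r_k,\ |z|\le4r_k,\ |w|\le\eta\}$ into the open ball of radius $5r_k$. Apply Proposition \ref{step} with this $\eta$, and conjugate back by $H_k$. We get a time $T_k$, which we may take larger than $T_{k-1}$, and a sequence of candidates for $F_{k+1}$ converging to $F_k$. Each candidate satisfies
\begin{equation}\label{cand}
\|F_{k+1}^t\circ\iota\|<5r_k\quad\text{on $K$, for all }t\ge T_k .
\end{equation}
Choose $\mathcal B_k$ so small that $\mathcal B_k\subset\mathcal B_{k-1}$ if $k\ge1$, and that every $F\in\mathcal B_k$ has the following properties:
\begin{itemize}
\item $F(\mathcal V)\cap\mathcal V\ne\emptyset$;
\item the diagonal entries $\lambda$ of $dF_O$ satisfy $\lambda^P\ne1$ for $P\in\Z^3$ with $0<\|P\|\le k$;
\item if $k\ge1$, then $\|F^t\circ\iota\|<5r_{k-1}$ on $K$ for $T_{k-1}\le t\le T_k$.
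\end{itemize}
These conditions are open, and they hold for $F_k$. The first follows from Lemma \ref{start}, or from $F_k\in\mathcal B_0$. The second follows from \eqref{short}, and the third from \eqref{cand} at the previous stage. Now take for $F_{k+1}$ a candidate in the interior of $\mathcal B_k$. Part (ii) of Proposition \ref{step} provides $H_{k+1}$.

The limit $F=\lim F_k$ is an automorphism lying in every $\mathcal B_k$. It fixes $O$, and its linear part is diagonal and unitary. The three properties above give all the assertions except the last.

For the last one, note that a conic automorphism maps $\{z=0\}$ onto itself. So its factor $1+g_2$ has no zeros, and it equals $1$ at $O$. By Hurwitz's theorem the same holds in the limit.
\end{proof}

\section{higher dimension and remarks}

\subsection{Proof of Theorem \ref{main}}
Let $F$ be given by Theorem \ref{three}. Choose $\lambda_4,\dots,\lambda_d$ of modulus one so that $\lambda_1,\dots,\lambda_d$ satisfy no multiplicative relation; such choices are dense. For $x\in\C^3$ and $y=(y_4,\dots,y_d)$, put
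$$
\widehat F(x,y)=\big(F(x),\ \lambda_4\phi(x)y_4,\ \dots,\ \lambda_d\phi(x)y_d\big).
$$
For $d=3$ this is just $F$. The map $\widehat F$ is an automorphism of $\C^d$ with a totally irrational fixed point at $O$. Along its orbits the ratios $|y_j|/|z|$ are constant, and $|z|$ is bounded below on $\mathcal V$. Hence $\widehat F^t\to O$ uniformly on the connected open set $\mathcal W=\mathcal V\times\{\|y\|<1\}$, which meets its image. It follows that $\bigcup_{t\ge t'}\widehat F^t(\mathcal W)$ is a basin of attraction for every $t'$. For large $t'$ it lies in any prescribed neighborhood of $O$.

Let $\Omega$ be the Fatou component containing $\mathcal W$. Its image is a Fatou component that meets $\Omega$, so $\widehat F(\Omega)=\Omega$. Every limit of iterates on $\Omega$ equals $O$ on $\mathcal W$, and hence everywhere. So $\widehat F^t\to O$ locally uniformly on $\Omega$, and $O\in\overline\Omega$. The differentials of the iterates at $O$ are unitary, so $O\notin\Omega$.

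It remains to prove the assertion on the eigenvalues. For $n\ge2000$ and $N=n^2-1$, the pair $(\alpha,\beta)=(1/N,1-n/N)$ has type $(n,n)$. As $\tau$ ranges over $\R$, the matrices $\Lambda_{\alpha,\beta}$ form a closed subgroup $\Gamma_n$ of the three-torus, in which those with $\tau>0$ irrational are dense. By \eqref{short}, any given non-trivial character of the torus is non-trivial on $\Gamma_n$ for large $n$. So the Haar measures of the groups $\Gamma_n$ converge weakly to that of the torus, and $\bigcup_n\Gamma_n$ is dense. Since $dF_O$ can be taken arbitrarily close to $\Lambda_{\alpha,\beta}$, the proof is complete. \qed

\subsection{Remarks}

\begin{remark}
The automorphisms of Theorem \ref{main} are formally conjugate at $O$ to a unitary rotation, so their basins cannot be detected from the formal normal form. In Theorem \ref{three} the eigenvalue $\lambda_1=e^{2\pi i\tau}$ is never perturbed. It can be any number of modulus one that is not a root of unity.
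\end{remark}

\begin{remark}\label{two}
The third variable is needed in our construction to make $\Omega$ invariant. An invariant component contains a path from a point to its image, and a high power of $z$ alone winds many times around $0$ along such a path. In $s^Az^N$ the factor $s^A$ cancels this winding, and this is what allows the first inequality in Definition \ref{adm}(c). With three variables the exponents of the monomials that do not wind form a lattice of rank two, which leaves room to exchange resonances. With two variables the rank is at most one. We do not know whether a totally irrational germ of $\C^2$ can have a basin of attraction in the sense of section 1.
\end{remark}

\end{document}
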